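# Random Reed–Solomon Codes Match Random Linear Codes at the Optimal Field Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Levi, Mosheiff and Shagrithaya proved that random Reed–Solomon (RS) codes and random linear codes have the same threshold rates for local coordinate-wise linear (LCL) properties. To come within $\varepsilon$ of the threshold for a property such as list-decodability, their theorem and its later refinements need a field of size $q\ge n\cdot2^{\Omega(1/\varepsilon)}$.

We remove the dependence on $\varepsilon$ and determine the best constant. If a property allows at most $M\ge2$ nontrivial constraints at each coordinate, the equivalence holds whenever $q\ge Mn/2$. A random RS code approaches the generalized Singleton bound for list size $L$ whenever $q\ge(L+1)n/2$. Both results hold in every characteristic, and neither constant can be lowered. In particular, $q\ge n/\varepsilon$ suffices for list-decoding within $\varepsilon$ of capacity, where the best previous bound was $n\cdot2^{O(1/\varepsilon^2)}$.

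## 1 Introduction

The *Reed–Solomon code* of dimension $k$ with evaluation points $\alpha_1,\dots,\alpha_n\in\mathbb F_q$ consists of the words $(f(\alpha_1),\dots,f(\alpha_n))$ with $\deg f<k$. Its *rate* is $R=k/n$. We compare two ensembles.

1. A *random RS code* has a uniformly random tuple of distinct evaluation points. Appendix A treats independent points.
2. A *random linear code* (RLC) is the kernel of a uniformly random $(n-k)\times n$ matrix.

A code is *$(\rho,L)$-list-decodable* if no ball of radius $\rho n$ contains $L+1$ codewords. It is *average-weight* $(\rho,L)$-list-decodable if no $L+1$ codewords have average distance at most $\rho n$ from a single word. The generalized Singleton bound [ST20] limits $\rho$ to essentially $\frac L{L+1}(1-R)$.

Levi, Mosheiff and Shagrithaya [LMS25] placed list-decodability and list-recoverability in the class of LCL properties. They showed that the two ensembles have the same threshold rate for such a property once $q/n$ is large enough. This paper determines how large $q/n$ must be.

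### 1.1 Our Contributions

The relevant parameter is the *width* $M$ of the property, the number of nontrivial constraints that may appear at one coordinate. For list-decodability and list-recoverability with fixed list size, the width is constant.

We prove that random RS codes attain the RLC threshold, up to an arbitrarily small gap, whenever $q\ge\max\{1,M/2\}\cdot n$. For list-decodability we sharpen the condition to $q\ge(L+1)n/2$. Matching counterexamples show that both constants are optimal.

### 1.2 Replacing the Union Bound

Earlier proofs rule out one pattern of constraints at a time and then sum over exponentially many patterns. That sum is the source of the factor $2^{\Omega(1/\varepsilon)}$.

We instead attach to each violated pattern a *rigid* subspace of $\mathbb F_q(X)^b$, which survives the deletion of a small fraction of the coordinates. The main step shows that any evaluation set has only $2^{o(n)}$ rigid subspaces. It follows that each of them behaves on a random evaluation set as it does on the whole field. On the whole field, the question reduces to counting roots.

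Several ideas are borrowed.

- The interpolation in Section 7.2 adapts the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26]; see also [Jer26].
- The use of exterior powers, the equalization of degrees and the reduction to two variables follow the proof of Schmidt's subspace theorem [Sch80].
- The counting uses ideas of Bombieri and Pila [BP89] and of Rónyai, Babai and Ganapathy [RBG01].
- Section 5.1 uses a Harder–Narasimhan-type filtration, and Section 6 uses the symmetrization of [VC71].

### 1.3 Background

Random RS codes attain the generalized Singleton bound over exponentially large fields [BGM23]. With a gap $\varepsilon$, quadratic fields suffice [GZ23], and so does $q\ge n+k\cdot2^{O(L/\varepsilon)}$ [AGGLZ25].

For a $b$-LCL property with profile family $\mathcal F$, Goyal, Guruswami, Sun and Wootters [GGSW26] improved the below-threshold failure probability of [LMS25] to
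$$|\mathcal F|\cdot b\left(\frac{2ebk}{\varepsilon(q-n)}\right)^{\varepsilon n/2}.$$
When $|\mathcal F|=2^{\Omega(n)}$, this still requires $q\ge k\cdot2^{\Omega(1/\varepsilon)}$. That paper and [YZ26] also repair the above-threshold direction of [LMS25], for $q$ a sufficiently large multiple of $k$.

Over prime fields, every RS code has polynomial-size lists up to capacity [BCPZZ26, Jer26]. However, full-length codes can have unbounded lists over prime fields, and superpolynomial lists in small characteristic [AGG26].

### 1.4 Open Problems

Our results need $n$ to be extremely large in terms of $\varepsilon$, because our count of rigid subspaces is only $2^{O(n/\log\log n)}$. The earlier theorems remain stronger for moderate $n$, give smaller failure probabilities for large $q$, and cover unbounded width. It would be useful to reach our field sizes with a reasonable bound on $n$.

For $(\rho,\ell,L)$-list-recoverability we obtain $q\ge(\ell+1)^{L+1}n/2$. We do not know the optimal constant for this particular property.

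## 2 Preliminaries

### 2.1 General Notation

Write $\mathbb F=\mathbb F_q$, $\mathbb K=\mathbb F(X)$ and $y_+=\max\{y,0\}$. The degree of a polynomial vector is the largest degree of its entries. For subspaces $U,V\subseteq\mathbb F^b$, put
$$\operatorname{rk}_V(U)=\dim U-\dim(U\cap V).$$
Throughout, $n$ is sufficiently large. Implied constants depend on the parameters declared fixed, and never on $n$ or $q$.

### 2.2 LCL Properties and Their Width

We use the framework of [LMS25], with $b\ge2$. A *profile* is a tuple $\mathcal V=(V_1,\dots,V_n)$ of subspaces of $\mathbb F^b$. A code *contains* $\mathcal V$ if it has $b$ distinct codewords that form an $n\times b$ matrix whose $i$-th row lies in $V_i$ for every $i$. A *$b$-LCL property* $\mathcal P$ is given by a nonempty family $\mathcal F$ of profiles. A code satisfies $\mathcal P$ if it contains a member of $\mathcal F$.

Put $c(U)=\sum_i\operatorname{rk}_{V_i}(U)$. Call $U$ *separating* if no two coordinates are equal on all of $U$. The threshold rates are
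$$R_{\mathcal V}=\min_{U\text{ separating}}\ \max_{U'\subsetneq U}\frac{c(U)-c(U')}{n(\dim U-\dim U')},\qquad R_{\mathcal P}=\min_{\mathcal V\in\mathcal F}R_{\mathcal V}.\tag{1}$$
By [LMS25, Theorem 3.1], an RLC of rate at least $R_{\mathcal P}+\varepsilon$ satisfies $\mathcal P$ with probability at least $1-q^{-\varepsilon n+b^2}$. An RLC of rate at most $R_{\mathcal P}-\varepsilon$ does so with probability at most $|\mathcal F|q^{-\varepsilon n+b^2}$.

The property has *width at most $M$* if, for each $i$, the set $\{V_i:\mathcal V\in\mathcal F\}$ has at most $M$ members other than $0$ and $\mathbb F^b$. The failure of $(\rho,\ell,L)$-list-recoverability has width at most $(\ell+1)^{L+1}$. Indeed, a constraint only records which of the $\ell$ listed symbols, if any, each codeword takes.

A *menu of size $m$* is a tuple $\mathcal M=(\mathcal M_1,\dots,\mathcal M_n)$ of sets of at most $m$ subspaces of $\mathbb F^b$, with $\mathbb F^b\in\mathcal M_i$ for every $i$. A profile is *admissible* if $V_i\in\mathcal M_i$ for all $i$.

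### 2.3 Subspaces of $\mathbb K^b$

Let $W\subseteq\mathbb K^b$ have dimension $r$. A *basis matrix* $A$ of $W$ has as its rows a basis of the module $W\cap\mathbb F[X]^b$. Its maximal minors are coprime and form the *Plücker vector* $p_W$. The *height* of $W$ is $h(W)=\deg p_W$. The *fiber* $W(x)$ is the row space of $A(x)$, and it has dimension $r$.

We identify a subspace of $\mathbb F^b$ with its $\mathbb K$-span and call it *constant*.

Given a profile and distinct evaluation points, define
$$E=\{P\in\mathbb F[X]^b:P(\alpha_i)\in V_i\text{ for all }i\},\qquad S_k=\{P\in E:\deg P<k\},$$
$$c(W)=h(W)+\sum_i\operatorname{rk}_{V_i}(W(\alpha_i)),\qquad \phi_k(W)=k\dim W-c(W).$$
This extends the earlier definition of $c$. The RS code contains $\mathcal V$ exactly when some $P\in S_k$ has distinct entries. Counting linear constraints gives
$$\dim(S_k\cap U)\ge\phi_k(U)\quad\text{for every constant }U.\tag{2}$$

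A basis $P_1,\dots,P_b$ of a module is *reduced* if its leading coefficient vectors are independent. In that case $\deg\sum u_jP_j=\max_j(\deg u_j+\deg P_j)$. We use the following standard fact [Kai80].

**Fact 2.1 (Popov form).** A rank-$B$ submodule of $\mathbb F[X]^B$ has reduced bases, and they all have the same degrees $\Delta_1\le\dots\le\Delta_B$. For one of them there is a permutation $\pi$ such that, for every $l$, all entries in column $\pi(l)$ have degree at most $\Delta_l$.

Fix a reduced basis $P_1,\dots,P_b$ of $E$, with degrees $\delta_1\le\dots\le\delta_b$, and let $W_r$ be the span of $P_1,\dots,P_r$. Then $\dim S_k=\sum_j(k-\delta_j)_+$. Also $\delta_b\le n$, since $E$ contains $\prod_i(X-\alpha_i)\,\mathbb F[X]^b$.

**Lemma 2.2.** The wedge product of a basis of $E\cap W$ has degree $c(W)$. Moreover $c(W_r)=\delta_1+\dots+\delta_r$, and every other $r$-dimensional $W$ has $c(W)\ge c(W_r)+\delta_{r+1}-\delta_r$.

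*Proof.* By the Chinese remainder theorem, $E\cap W$ has $\mathbb F$-codimension $\sum_i\operatorname{rk}_{V_i}(W(\alpha_i))$ in $W\cap\mathbb F[X]^b$. This codimension is the degree of the determinant of the change of basis, which gives the first claim.

The wedges $P_I=\bigwedge_{j\in I}P_j$ with $|I|=r$ form a reduced basis of $\bigwedge^rE$, with degrees $\sum_{j\in I}\delta_j$. The wedge for $W_r$ is $P_{[r]}$. The wedge for any other $W$ involves some $P_I$ with $I\ne[r]$. ∎

## 3 Organization and Formal Statements of Main Results

In this section $\mathcal C$ is a random RS code of length $n\le q$ and rate $R$.

### 3.1 The Equivalence Theorem

**Theorem 3.1 (Threshold theorem).** Fix $b,M\ge2$ and $\varepsilon>0$, and let $\mathcal P$ be a $b$-LCL property.

1. If $R\le R_{\mathcal P}-\varepsilon$, the width of $\mathcal P$ is at most $M$, and $q\ge Mn/2$, then $\Pr[\mathcal C\text{ satisfies }\mathcal P]\le e^{-\Omega(n)}$.
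2. If $R\ge R_{\mathcal P}+\varepsilon$, then $\Pr[\mathcal C\text{ satisfies }\mathcal P]\ge1-e^{-\Omega(n)}$.

If in addition $q\ge10n/\varepsilon$, both statements also hold for independent evaluation points.

### 3.2 List-Decodability and Optimality

**Theorem 3.2 (List-decodability).** Fix $L\ge1$ and $\varepsilon>0$. If $q\ge(L+1)n/2$, then with probability $1-e^{-\Omega(n)}$ the code $\mathcal C$ is average-weight $\big(\frac L{L+1}(1-R-\varepsilon),L\big)$-list-decodable.

Taking $L=\lfloor1/\varepsilon\rfloor$ and gap $\varepsilon-\frac1{L+1}$ gives the following.

**Corollary 3.3.** Fix $0<\varepsilon<1$. If $q\ge n/\varepsilon$, then $\mathcal C$ is $(1-R-\varepsilon,\lfloor1/\varepsilon\rfloor)$-list-decodable with probability $1-e^{-\Omega(n)}$.

**Theorem 3.4 (Optimality).** Fix $0<R<1$ and $\kappa\ge1$. Let $n=\lfloor q/\kappa\rfloor$ and $k=\lfloor Rn\rfloor$. Each of the following holds with probability $1-o(1)$ along an infinite sequence of fields.

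1. If $\kappa<M/2$, then for some fixed $\varepsilon>0$, $\mathcal C$ satisfies a $2$-LCL property of width $M$ with $R_{\mathcal P}\ge R+\varepsilon$.
2. If $\kappa<(L+1)/2$, then for some fixed $\varepsilon>0$, $\mathcal C$ is not $\big(\frac L{L+1}(1-R-\varepsilon),L\big)$-list-decodable.
3. If $\kappa\ge1/R$ and $\varepsilon=(1-R)^2/(9\kappa)$, then some ball of radius $(1-R-\varepsilon)n$ contains $\Omega(n)$ codewords.

Thus the constants in Theorems 3.1 and 3.2 are exact, and Corollary 3.3 has the right order.

Section 4 derives Theorems 3.1 and 3.2 from two propositions, which are proved in Sections 5–7. Section 8 proves Theorem 3.4.

## 4 Random RS Codes Attain the RLC Threshold

The following definition compares an arbitrary subspace with constant ones, over the whole field. It does not involve the evaluation points.

**Definition 4.1.** Let $\mathcal U$ be a set of constant subspaces that includes $0$ and $\mathbb F^b$. Let $V^*$ be the intersection of all subspaces in the menu $\mathcal M$. The menu is *$\tau$-tame relative to $\mathcal U$* if for every $W\supseteq V^*$ there is a random $U\in\mathcal U$ with $\mathbb E\dim U=\dim W$ such that the functions
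$$f_i(W,x)=\max_{V\in\mathcal M_i}\big(\mathbb E\operatorname{rk}_V(U)-\operatorname{rk}_V(W(x))\big)$$
satisfy $\sum_{x\in\mathbb F}f_i(W,x)\le\tau h(W)$ for every $i$.

Note that $0\le f_i\le b$, since $\mathbb F^b\in\mathcal M_i$.

For nonempty $Z\subseteq[b]$, let $V_Z$ consist of the vectors that are constant on $Z$. For a partition $\pi$ of $[b]$, let $U_\pi$ consist of the vectors that are constant on each part.

**Proposition 4.2 (Tame menus).**

1. Let $M\ge2$. A menu with at most $M$ subspaces other than $0$ and $\mathbb F^b$ at each coordinate is $(M/2)$-tame relative to the set of all constant subspaces.
2. The menu with $\mathcal M_i=\{V_Z:\emptyset\ne Z\subseteq[b]\}$ is $(b/2)$-tame relative to the set consisting of $0$ and all $U_\pi$.

**Proposition 4.3 (Solution spaces).** Fix $b,m$, $\tau\ge1$ and $\varepsilon>0$. Let $\mathcal M$ be a menu of size $m$ that is $\tau$-tame relative to $\mathcal U$, and let $q\ge\tau n$. With probability $1-e^{-\Omega(n)}$, the following holds for all admissible profiles, all $k\ge0$, and every maximizer $U^*$ of $\phi_k$ on $\mathcal U$.

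1. $\dim S_k\le\phi_k(U^*)+\varepsilon n$.
2. Every $P\in E$ with $\deg P<k-\varepsilon n$ lies in $U^*$.

*Proof of Theorem 3.1 given Propositions 4.2 and 4.3.* We apply Proposition 4.3 with $\varepsilon/2$.

*Below the threshold.* Let $\mathcal V\in\mathcal F$ and $k'=k+\lceil\varepsilon n/2\rceil$, so that $k'<R_{\mathcal V}n$. Let $U^*$ maximize $\phi_{k'}$ over constant subspaces. Then $c(U^*)-c(U')\le k'(\dim U^*-\dim U')$ for all $U'\subsetneq U^*$. By (1), $U^*$ is not separating. Every $P\in S_k$ lies in $U^*$, so it has two equal entries. This holds for all $\mathcal V\in\mathcal F$ simultaneously.

*Above the threshold.* We compare dimensions, as in [YZ26]. By (1), there are $\mathcal V\in\mathcal F$ and a separating $U$ with $\phi_k(U')\le\phi_k(U)-\varepsilon n$ for all $U'\subsetneq U$. For $u\ne v$, let $U_{uv}=\{y\in U:y_u=y_v\}$, a proper subspace of $U$.

The space $S_k\cap U_{uv}$ is the solution space of the single profile $(V_i\cap U_{uv})_i$, whose menu is $1$-tame. Let $\phi'_k$ be the potential of that profile. Since $k\le n$, every constant $U'$ satisfies
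$$\phi_k'(U')=\sum_i\dim(V_i\cap U_{uv}\cap U')-(n-k)\dim U'\le\phi_k(U'\cap U_{uv})\le\phi_k(U)-\varepsilon n.$$
By Proposition 4.3 and (2), with probability $1-e^{-\Omega(n)}$ each $S_k\cap U_{uv}$ is a proper subspace of $S_k\cap U$. Fewer than $q$ proper subspaces cannot cover a vector space over $\mathbb F_q$. Hence some $P\in S_k$ has distinct entries.

Independent evaluation points are handled in Appendix A. ∎

*Proof of Theorem 3.2 given Propositions 4.2 and 4.3.* Let $b=L+1$, and apply Proposition 4.3 with $\varepsilon/2$ to the menu of Proposition 4.2(2).

Consider $b$ distinct polynomials of degree below $k$ and a received word. Let $Z_i$ index the polynomials that agree with the word at coordinate $i$, or be any singleton if none do. Suppose that the average distance is at most $\frac L{L+1}(1-R-\varepsilon)n$. Then the profile $(V_{Z_i})_i$ has
$$c(\mathbb F^b)=\sum_i(|Z_i|-1)\ge L(k+\varepsilon n).$$
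For $k'=k+\lceil\varepsilon n/2\rceil$, this gives $\phi_{k'}(\mathbb F^b)<k'=\phi_{k'}(V_{[b]})$. So the maximizer $U^*$ is not $\mathbb F^b$. No other member of $\mathcal U$ is separating, and the tuple of polynomials lies in $U^*$. This contradicts distinctness. ∎

## 5 Tame Menus: Proof of Proposition 4.2

### 5.1 Menus of Bounded Width

**Lemma 5.1.** For every $W$ there is a random constant subspace $U$ with $\mathbb E\dim U=\dim W$ and the following property. For every profile, of any length and on any distinct points, whose entries take at most two values, $c(W)\ge\mathbb E\,c(U)$.

*Proof of Proposition 4.2(1) given Lemma 5.1.* Fix $i$. The subspaces $0$ and $\mathbb F^b$ contribute the value $0$ to the maximum defining $f_i$. So the points $x$ with $f_i(W,x)>0$ can be split into $M$ sets, according to the subspace that attains the maximum.

Take any two of these sets as evaluation points, each point carrying its maximizing subspace. Lemma 5.1 says that the sum of $f_i$ over the two sets is at most $h(W)$. Averaging over all pairs of sets gives $\sum_xf_i(W,x)\le Mh(W)/2$. ∎

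*Proof of Lemma 5.1.* Build a flag $0=U_0\subsetneq\dots\subsetneq U_t=\mathbb F^b$ of constant subspaces by choosing $U_j$ to maximize
$$\theta_j=\frac{\dim(W\cap U_j)-\dim(W\cap U_{j-1})}{\dim U_j-\dim U_{j-1}}.$$
Since $U_{j+1}$ was a candidate at step $j$, we have $1\ge\theta_1\ge\dots\ge\theta_t\ge0$. Set $\theta_0=1$ and $\theta_{t+1}=0$, and let $U=U_j$ with probability $\theta_j-\theta_{j+1}$. Then $\mathbb E\dim U=\dim W$ and
$$\mathbb E\,c(U)=\sum_j\theta_j\big(c(U_j)-c(U_{j-1})\big).$$

Let the profile take the values $V$ and $V'$. Choose a basis of each $U_j/U_{j-1}$ in which the images of $V\cap U_j$ and $V'\cap U_j$ are both coordinate subspaces. Lift these bases to a basis of $\mathbb F^b$.

For a basis vector $s$ of level $j$, let $w_s$ count the indices $i$ for which the image of $V_i\cap U_j$ does not contain $s$. The weights of level $j$ sum to $c(U_j)-c(U_{j-1})$. Moreover, coordinate $s$ of every vector in $E\cap U_j$ vanishes at these $w_s$ points.

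Choose a basis of $E\cap W$ adapted to the flag. Its matrix is block triangular. By the maximality of $\theta_j$, every set $S$ of columns of the $j$-th diagonal block has rank at least $\theta_j|S|$. Choosing columns greedily by decreasing weight therefore yields a nonzero maximal minor of this block whose columns have total weight at least $\theta_j(c(U_j)-c(U_{j-1}))$. The degree of that minor is at least this weight.

The product of these minors is a maximal minor of the whole matrix. By Lemma 2.2, its degree is at most $c(W)$. ∎

### 5.2 The List-Decoding Menu

Let $W$ contain the all-ones vector $\mathbf 1$, and let it have dimension $r$, height $h$ and basis matrix $A$. Write $\pi(Z)$ for the number of parts of $\pi$ that meet $Z$. Then $\operatorname{rk}_{V_Z}(W(x))=\operatorname{rank}A(x)_Z-1$ and $\operatorname{rk}_{V_Z}(U_\pi)=\pi(Z)-1$.

It therefore suffices to find a random partition $\pi$ with $r$ parts on average, and a function $f$, such that
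$$\operatorname{rank}A(x)_Z\ge\mathbb E\,\pi(Z)-f(x)\ \text{ for all }x,Z,\qquad\sum_xf(x)\le bh/2.\tag{3}$$

A *staircase* is a basis matrix together with an ordered partition $(K_1,\dots,K_r)$ of its columns into nonempty parts, such that row $j$ vanishes on $K_1\cup\dots\cup K_{j-1}$ and has no zero entry on $K_j$. Unimodular row reduction produces one, because no column of $A$ is zero.

Let $h_j$ be the largest degree of an entry of row $j$ on $K_j$. A product of one such entry from each row is a maximal minor, so $\sum_jh_j\le h$. Also $h_1=0$, because $\mathbf 1$ is a polynomial combination of the rows.

The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. So the partition $(K_j)$ satisfies the first inequality of (3) when $f(x)$ counts the entries of the diagonal blocks that vanish at $x$. For this choice, $\sum_xf(x)\le\sum_j|K_j|h_j$. We are done if some staircase has $\sum_j|K_j|h_j\le bh/2$, so assume that none does.

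Every staircase then has a part of size greater than $b/2$, at some position $j\ge2$. Choose a staircase with $j$ minimal. All its other parts have size less than $b/2$.

Consider the $2$-row block formed by rows $j-1,j$ and columns $K=K_{j-1}\cup K_j$. Let $h'$ be the largest degree of its $2\times2$ minors, so that $h'+\sum_{l\ne j-1,j}h_l\le h$. Split its columns into $t+1\ge2$ classes of $\mathbb K$-proportional vectors. Write column $a$ of class $C$ as $\lambda_av_C$, where $v_C$ has coprime entries, and put $h_C=\max_{a\in C}\deg\lambda_a$. For $C\ne C'$,
$$h_C+h_{C'}+\deg\det(v_C,v_{C'})\le h'.\tag{4}$$

A unimodular operation sends $v_C$ to $(1,0)^{\mathsf T}$. It yields a staircase with parts $C$ and $K\setminus C$ at positions $j-1$ and $j$, whose degrees are $h_C$ and at most $h'-h_C$. By minimality of $j$, we have $|C|\le b/2$. If $h_C\ge h'/2$, then
$$|C|h_C+(b-|C|)(h'-h_C)\le bh'/2,$$
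and this staircase contradicts our assumption. Hence $h_C<h'/2$ for every $C$.

Let $\pi$ keep the parts outside $K$. With probability $1/t$ it splits $K$ into its classes, and otherwise it keeps $K$ whole. It has $r$ parts on average. If $Z$ meets $s$ classes, then $K$ contributes $\psi(s)$ to $\mathbb E\,\pi(Z)$, where $\psi(0)=0$ and $\psi(s)=1+(s-1)/t\le2$ for $s\ge1$. Put
$$f'(x)=\#\{a\in K:\lambda_a(x)=0\}+\tfrac1t\,\#\big\{\{C,C'\}:C\ne C',\ \det(v_C,v_{C'})(x)=0\big\}.$$

We claim that the block, restricted to $Z$ and evaluated at $x$, has rank at least $\psi(s)-f'(x)$. Discard the columns with $\lambda_a(x)=0$. Each lowers $\psi$ by at most $1$, which the first term of $f'$ covers. Suppose that $s'$ classes remain. If $s'=0$ or the rank is $2$, the claim is clear. Otherwise the rank is $1$, and $\binom{s'}2\ge s'-1$ determinants vanish, which the second term covers.

Finally, (4) gives
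$$\sum_xf'(x)\le\sum_C(|C|-1)h_C+\frac{t+1}2h'\le\frac{|K|h'}2\le\frac{bh'}2.$$
Treating the other diagonal blocks as before, we obtain (3). ∎

## 6 Solution Spaces of a Random RS Code: Proof of Proposition 4.3

Fix a menu and distinct evaluation points. Call $W$ *$\gamma$-rigid* if, for some admissible profile and some $0<r<b$, we have $W=W_r$ and $\delta_{r+1}-\delta_r\ge\gamma n$. Such a $W$ is the span of the vectors of $E$ of degree below $\delta_{r+1}$, so it contains $V^*$. Also $h(W)\le c(W)\le bn$.

**Proposition 6.1 (Few rigid subspaces).** Fix $b,m$ and $\gamma>0$, and let $q\le n^2$. For every menu of size $m$ and every choice of distinct evaluation points, there are at most $2^{O(n/\log\log n)}$ $\gamma$-rigid subspaces.

We prove this in Section 7. It implies that rigid subspaces see a typical sample of the field.

**Lemma 6.2.** Fix $\gamma,\eta>0$. In the setting of Proposition 4.3, with probability $1-e^{-\Omega(n)}$, every $\gamma$-rigid $W$ satisfies
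$$\sum_if_i(W,\alpha_i)\le h(W)+\eta n.$$

*Proof of Proposition 4.3 given Lemma 6.2.* Take $\gamma=\varepsilon/(2b^2)$ and $\eta=\varepsilon/2$. Let $r_0=\#\{j:\delta_j<k\}$. Item 1 is trivial if $r_0=0$. Otherwise, let $r\ge r_0$ be minimal such that $r=b$ or $\delta_{r+1}-\delta_r\ge\gamma n$. Then $\delta_j\le k+b\gamma n$ for all $j\le r$, so Lemma 2.2 gives
$$\dim S_k\le\phi_k(W_r)+\varepsilon n/2.$$
If $r=b$, then $W_r\in\mathcal U$ and item 1 follows. Otherwise $W_r$ is rigid, and with $U$ as in Definition 4.1,
$$c(W_r)\ge h(W_r)+\mathbb E\,c(U)-\sum_if_i(W_r,\alpha_i)\ge\mathbb E\,c(U)-\varepsilon n/2.$$
Hence $\phi_k(W_r)\le\phi_k(U^*)+\varepsilon n/2$, which proves item 1.

For item 2, suppose that $P\notin U^*$. The vectors $X^aP$ with $0\le a<k-\deg P$ lie in $S_k$ and are independent modulo $S_k\cap U^*$. There are more than $\varepsilon n$ of them, so (2) contradicts item 1. ∎

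*Proof of Lemma 6.2 given Proposition 6.1.* For $I\subseteq[n]$, let $\mathcal R^I$ be the set of subspaces that are $(\gamma/2)$-rigid through a profile with $V_i=\mathbb F^b$ for all $i\in I$. This set does not depend on $(\alpha_i)_{i\in I}$.

If $|I|\le\gamma n/2$, then $\mathcal R^I$ contains every $\gamma$-rigid $W$. To see this, remove the constraints on $I$ to obtain a module $E'$. We have $E\subseteq E'$ and $\prod_{i\in I}(X-\alpha_i)E'\subseteq E$, so $\delta_j-|I|\le\delta'_j\le\delta_j$ for all $j$. The gap therefore remains at least $\gamma n/2$. The vectors $P_1,\dots,P_r$ have degree below $\delta'_{r+1}$, so $W'_r=W$.

*The case $q\le n^2$.* View $[n]$ as a subset of $\mathbb Z/q\mathbb Z$, and extend $\alpha$ to a uniformly random bijection $\mathbb Z/q\mathbb Z\to\mathbb F$. Fix a shift $t\ne0$. The graph joining $i$ to $i+t$ is $3$-colorable. So $[n]$ splits into $K=O(1)$ blocks $I$, each with $|I|\le\gamma n/4$ and $I\cap(I+t)=\emptyset$.

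Fix a block $I$. Condition on the values of $\alpha$ outside $I\cup(I+t)$, and on the unordered pairs $\{\alpha_i,\alpha_{i+t}\}$ for $i\in I$. This determines $\mathcal R^{I'}$, where $I'=(I\cup(I+t))\cap[n]$. For each $W\in\mathcal R^{I'}$, the sum
$$\sum_{i\in I}\big(f_i(W,\alpha_i)-f_i(W,\alpha_{i+t})\big)$$
has independent symmetric terms in $[-b,b]$. By Hoeffding's inequality, it exceeds $\eta n/K$ with probability $e^{-\Omega(n)}$.

By Proposition 6.1, $|\mathcal R^{I'}|=2^{o(n)}$, so we may take a union bound over $W$, $I$ and $t$. Summing over the blocks and averaging over all $t\in\mathbb Z/q\mathbb Z$, we obtain for every $\gamma$-rigid $W$
$$\sum_if_i(W,\alpha_i)\le\frac1q\sum_i\sum_xf_i(W,x)+\eta n\le\frac{\tau n}q\,h(W)+\eta n\le h(W)+\eta n.$$

*The case $q>n^2$.* Here the trivial bound $|\mathcal R^I|\le bm^n$ suffices. Split $[n]$ into $K=O(1)$ blocks of size at most $\gamma n/2$. Fix a block $I$, condition on the points outside it, and let $W\in\mathcal R^I$.

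For each $i$, only $O(n)$ points $x$ have $f_i(W,x)>\eta/2$. So each successive $\alpha_i$ with $i\in I$ is such a point with conditional probability $O(1/n)$. The probability that at least $\eta n/(2bK)$ of them are is $n^{-\Omega(n)}$. After a union bound, $\sum_if_i(W,\alpha_i)\le\eta n$ for every $\gamma$-rigid $W$. ∎

## 7 There Are Few Rigid Subspaces: Proof of Proposition 6.1

At the cost of a factor $O(n)$, we restrict to the set $\mathcal R$ of $\gamma$-rigid subspaces with a given dimension $r$, a given height $h\le bn$, and a given nonzero Plücker coordinate, which we number $1$.

Let $B=\binom br$. Identify $\bigwedge^{b-r}\mathbb K^b$ with $\mathbb K^B$ so that $p_W\wedge y=\sum_sp_{W,s}y_s$. For $2\le s\le B$, put $g_{W,s}=-p_{W,s}/p_{W,1}$.

For a rational function $g$, let $\partial_jg$ be the coefficient of $t^{j-1}$ in $g(X+t)$, and let $\operatorname{jet}_dg=(\partial_1g,\dots,\partial_dg)$. If $g=u/v$ with $\deg u,\deg v\le h$, then the entries of $v^d\operatorname{jet}_dg$ are polynomials of degree at most $dh$. For a set $J$ of positive integers, write $H_J=\sum_{j\in J}1/j$.

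**Lemma 7.1 (Sparse differential equations).** There is a constant $C_0$ with the following property. Let $s\ge2$, $d\le n^{1/3}$ and $J\subseteq[d]$ with $H_J\ge C_0$. Then some nonzero $G_J\in\mathbb F[X,(Y_j)_{j\in J}]$ of total degree at most $n^2$ satisfies $G_J(X,\operatorname{jet}_dg_{W,s})=0$ for all $W\in\mathcal R$.

**Lemma 7.2 (Few functions of the jets).** For each $s\ge2$, the set $\mathcal R$ splits into $2^{O(n/\log n)}$ classes with the following property. Each class has an integer $d\le n$ such that the functions
$$W\mapsto A(\operatorname{jet}_dg_{W,s}),\qquad A\in\overline{\mathbb F}[Y_1,\dots,Y_d],\quad\deg A\le md,$$
restricted to the class, form an $\overline{\mathbb F}$-space of dimension $2^{O(d/\log\log n)}$.

### 7.1 Proof of Proposition 6.1 Given Lemma 7.2

Take the common refinement of the $B-1$ partitions. Let $\mathcal R'$ be one of its classes, with integers $d_2,\dots,d_B$. We construct a linearly independent family of functions on $\mathcal R'$, one for each member.

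List $\mathcal M_i$ as $V_{i,1},\dots,V_{i,m}$, allowing repetitions. For each $W,i,\nu$ there is a linear form $\ell_{W,i,\nu}$ that is nonzero at $p_W(\alpha_i)$ and vanishes on the Plücker vector of every $r$-space on which $\operatorname{rk}_{V_{i,\nu}}$ is smaller than on $W(\alpha_i)$. To construct it, take a maximal set of functionals that vanish on $V_{i,\nu}$ and are independent on $W(\alpha_i)$. Extend it to $r$ functionals independent on $W(\alpha_i)$, and take their wedge.

Let $W'\in\mathcal R'$ differ from $W$. For a profile that makes $W'$ rigid, Lemma 2.2 gives $c(W')<c(W)$. The heights are equal, so
$$\ell_{W,i,\nu}(p_{W'}(\alpha_i))=0\quad\text{for some }i,\nu.\tag{5}$$

Define
$$\mathcal L_{W,\nu}=\{P\in\overline{\mathbb F}[X]^B:\deg P<h+n,\ \ell_{W,i,\nu}(P(\alpha_i))=0\text{ for all }i\}.$$
For any $W'\in\mathcal R'$, the vectors of degree below $h+n$ proportional to $p_{W'}$ are the $u\,p_{W'}$ with $\deg u<n$. So $\mathcal L_{W,\nu}$ contains a nonzero one exactly when $\ell_{W,i,\nu}(p_{W'}(\alpha_i))=0$ for some $i$.

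For each $s$, choose $\lceil(2h+n)/d_s\rceil$ distinct points of $\overline{\mathbb F}$ at which no $p_{W',1}$ vanishes. The numerator of $P_s+g_{W',s}P_1$ has degree below $2h+n$. Hence $P$ is proportional to $p_{W'}$ if and only if, for every $s$, this function vanishes to order $d_s$ at each point $x$ chosen for $s$.

These conditions form a linear system on $\mathcal L_{W,\nu}$. It has $d_s$ equations for each pair $(s,x)$, and their coefficients are affine functions of $(\operatorname{jet}_{d_s}g_{W',s})(x)$.

At $W'=W$ the system has only the zero solution, so some minor of order $\dim\mathcal L_{W,\nu}$ is nonzero there. Let $F_W$ be the product of these minors over $\nu\in[m]$, viewed as a function of $W'$. Then $F_W(W)\ne0$, while (5) gives $F_W(W')=0$ for all $W'\ne W$. So the functions $F_W$ are linearly independent.

Each $F_W$ is a polynomial of degree at most $md_s$ in the block of variables belonging to $(s,x)$. Evaluation at $x$ cannot increase the dimension in Lemma 7.2. Therefore
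$$\log|\mathcal R'|\le\sum_s\Big\lceil\frac{2h+n}{d_s}\Big\rceil\cdot O\Big(\frac{d_s}{\log\log n}\Big)=O\Big(\frac n{\log\log n}\Big).\qquad∎$$

### 7.2 Sparse Differential Equations: Proof of Lemma 7.1

#### Equalizing the degrees

For each subspace $V$ in the menu, fix a basis of $\mathbb F^b$ that extends a basis of $V$. Let $\Theta_V$ be the change of coordinates on $\mathbb F^B$ to the induced wedge basis. Let $a_{V,s}\le b$ be the number of factors of the $s$-th wedge that lie outside $V$.

Let $W\in\mathcal R$ be rigid through the profile $\mathcal V$. Every $\xi\in\bigwedge^{b-r}E$ satisfies
$$(X-\alpha_i)^{a_{V_i,s}}\ \text{ divides }\ (\Theta_{V_i}\xi)_s\quad\text{for all }i,s.\tag{6}$$

The wedges $P_I$ with $|I|=b-r$ form a reduced basis of this module. Let their degrees be $\Delta_1\le\dots\le\Delta_B\le bn$. By Lemma 2.2, $\sum_j\delta_j=\sum_i\operatorname{codim}V_i$. Multiplying by $\binom{b-1}r$ gives
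$$\sum_l\Delta_l=\sum_{i,s}a_{V_i,s}=:\Sigma.$$
The largest degree belongs to $I=\{r+1,\dots,b\}$, and $\Gamma:=\Delta_B-\Delta_{B-1}\ge\gamma n$. Every other $P_I$ satisfies $p_W\wedge P_I=0$.

Take the basis $\xi_1,\dots,\xi_B$ of Fact 2.1, and put $w_{\pi(l)}=\min\{\Delta_l,\Delta_{B-1}\}$. Then
$$\deg\xi_{l,s}\le w_s\ \ (l<B),\qquad\deg\xi_{B,s}\le w_s+\Gamma,\qquad\sum_sw_s=\Sigma-\Gamma.\tag{7}$$
The vectors $\xi_1,\dots,\xi_{B-1}$ have degree below $\Delta_B$. They therefore span the hyperplane $y_1=\sum_{s\ge2}g_{W,s}y_s$.

#### The monomials

Introduce variables $Y_{s,j}$ for $s\in[B]$ and $j\in[d]$, and write $Y_s(t)=\sum_jY_{s,j}t^{j-1}$. We use the same notation for other arrays of variables. All series in $t$ are taken modulo $t^d$.

For an exponent vector $e$, put $|e_s|=\sum_je_{s,j}$ and $\omega(e)=\sum_{s,j}je_{s,j}$. Set
$$\lambda=2Bd^2,\qquad D=\lambda H_{[d]},\qquad N=\lambda(Bd+1)-Bd^2,\qquad\mathcal S=\{e:\omega(e)\le N\}.$$

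**Claim 7.3.** Let $e$ be uniform in $\mathcal S$. Then $\mathbb E[N-\omega(e)]\le2\lambda$, and for all $s$ and all $J'\subseteq[d]$,
$$\mathbb E\Big|\sum_{j\in J'}e_{s,j}-\lambda H_{J'}\Big|\le4\lambda.$$

*Proof.* Let $N'=\lambda(Bd+1)$, and add a uniform point of $[0,1)^{Bd}$ to $e$. The resulting point $y$ is uniform on a subset of the simplex $\{y\ge0:\omega(y)\le N'\}$. This subset contains the copy of the simplex scaled by $N/N'$. Since $(N/N')^{Bd}\ge1/2$, the density of $y$ is at most twice the uniform density on the simplex.

Under the uniform distribution, the $Bd+1$ numbers $jy_{s,j}$ and $N'-\omega(y)$ each have mean $\lambda$ and variance at most $\lambda^2$, and their covariances are negative. So $\sum_{j\in J'}y_{s,j}$ has mean $\lambda H_{J'}$ and variance at most $2\lambda^2$. Passing from $y$ to $e$ changes this sum by at most $d\le\lambda$. Also $N-\omega(e)\le N'-\omega(y)$. Both bounds follow. ∎

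Put $C_1=8(B+1)$. By Markov's inequality, at least half of the vectors $e\in\mathcal S$ satisfy
$$|e_s|\le D+C_1\lambda\ \text{ for all }s,\qquad\sum_{j\notin J}e_{1,j}\le D-\lambda H_J+C_1\lambda.\tag{8}$$

#### Interpolation

We seek a nonzero $Q\in\mathbb F[X][Y]$ supported on these monomials and satisfying one local condition for each $i$ and each $V\in\mathcal M_i$. Write $T=X-\alpha_i$ and $a_s=a_{V,s}$, and substitute new variables $U_{s,j}$ according to
$$(\Theta_VY(t))_s=(T+t)^{a_s}U_s(t).$$
We require that the result have $T$-adic order at least $D\sum_sa_s$.

Under this substitution, a variable with second index $j$ becomes a combination of terms $T^{a_s-l}U_{s,j-l}$ with $l\ge0$. So $Y^{e'}$ becomes a combination of terms $T^aU^e$ with
$$\omega(e)\le\omega(e'),\qquad a=\sum_sa_s|e_s|-\big(\omega(e')-\omega(e)\big).$$
Every term $T^aU^e$ arising from $Q$ therefore has $e\in\mathcal S$ and $a\ge\sum_sa_s|e_s|-(N-\omega(e))$. By Claim 7.3, the number of coefficients that must vanish is at most
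$$\sum_{e\in\mathcal S}\Big(1+b\sum_s\big|D-|e_s|\big|+N-\omega(e)\Big)=O(\lambda|\mathcal S|).$$

There are at most $mn$ pairs $(i,V)$, and at least $|\mathcal S|/2$ available monomials. Hence a nonzero $Q$ exists with $\deg_XQ=O(\lambda n)$. Its total degree is $O(d^2n)\le n^2$, and it does not depend on $W$.

#### High multiplicity along each hyperplane

Fix $W$, and substitute $Y(t)=\sum_l\xi_l(X+t)Z_l(t)$. This is an invertible linear change of variables over $\mathbb K$.

By (6), at each $\alpha_i$ it factors through the local substitution for $V_i$, with polynomial coefficients. So a nonzero coefficient of $Z^e$ in $Q$ is a polynomial in $X$ of degree at least $D\Sigma$. By (7) and (8), its degree is at most
$$O(\lambda n)+D(\Sigma-\Gamma)+\Gamma|e_B|.$$
Since $\Gamma\ge\gamma n$, every monomial $Z^e$ that occurs has $|e_B|\ge D-C_2\lambda$, for a constant $C_2$.

Define $\Lambda(t)=Y_1(t)-\sum_{s\ge2}g_{W,s}(X+t)Y_s(t)$. Under the substitution, $\Lambda(t)=u(X+t)Z_B(t)$ for some nonzero $u\in\mathbb K$. So its coefficients $\Lambda_1,\dots,\Lambda_d$ span the same $\mathbb K$-space as the variables $Z_{B,j}$.

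Now write $Q$ in the variables $\Lambda_j$ and $Y_{s,j}$ with $s\ge2$. Every monomial has degree at least $D-C_2\lambda$ in the $\Lambda_j$. By (8), its degree in the $\Lambda_j$ with $j\notin J$ is at most $D-\lambda H_J+C_1\lambda$. Take $C_0=C_1+C_2+1$. Then every monomial involves some $\Lambda_j$ with $j\in J$. In other words, $Q$ vanishes identically under
$$Y_{1,j}\mapsto[t^{j-1}]\sum_{s\ge2}g_{W,s}(X+t)Y_s(t)\qquad(j\in J).\tag{9}$$

#### Isolating one ratio

Fix $s\ge2$. Call a $Y$-variable *auxiliary* unless it is $Y_{s,1}$ or one of the $Y_{1,j}$ with $j\in J$. The right side of (9) equals $(\partial_jg_{W,s})Y_{s,1}$ plus a linear form in the auxiliary variables.

Choose a monomial of least degree in the auxiliary variables that has a nonzero coefficient $Q'$ in $Q$. Comparing coefficients of that monomial shows that $Q'$ vanishes under $Y_{1,j}\mapsto(\partial_jg_{W,s})Y_{s,1}$. So does each of its homogeneous components in the $Y$-variables. Take a nonzero component and set $Y_{s,1}=1$. The result is the required $G_J$. ∎

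### 7.3 From Differential Equations to a Dimension Bound: Proof of Lemma 7.2

Fix $s$, let $d_0=\lfloor n^{1/3}\rfloor$, and take the polynomials $G_J$ for all $J\subseteq[d_0]$ with $H_J\ge C_0$. For each $g=g_{W,s}$ we record some data. The classes will consist of the subspaces with equal data.

#### Choosing the scale

Let $\mathcal A$ be the set of all coefficients of the $G_J$, viewed as polynomials in $Y_{j+1},\dots,Y_{d_0}$, over all $j$. Then $|\mathcal A|=n^{O(d_0)}$.

Call $j\in[d_0]$ *bound* if some $A_j\in\mathcal A\cap\mathbb F[X,Y_1,\dots,Y_j]$ satisfies
$$A_j(X,\operatorname{jet}_jg)=0,\qquad A_j(X,\operatorname{jet}_{j-1}g,Y_j)\ne0.$$
Let $J$ be the set of indices that are not bound. We claim that $H_J<C_0$. Otherwise, substitute $\partial_1g,\partial_2g,\dots$ into $G_J$ one at a time. The index at which the polynomial first becomes zero lies in $J$ and is bound, a contradiction.

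It follows that $\sum_a2^{-a}|J\cap[2^a]|\le2H_J<2C_0$. On the other hand, the sum of $1/a$ over the range $\log^2n\le2^a\le d_0$ is $\Omega(\log\log n)$. So for some $d=2^a$ in this range, the number $\rho=|J\cap[d]|$ satisfies
$$\rho\log d=O(d/\log\log n).\tag{10}$$
In particular $\rho<d$. Record $d$, $J\cap[d]$, and the polynomials $A_j$ for the bound $j\le d$.

#### Equations with independent gradients

We use three standard facts over $\overline{\mathbb F}$ [Hei83].

- The degrees of the components of a set defined by at most $d$ equations of degree at most $\Delta$ sum to at most $\Delta^d$.
- Linear projection does not increase degree.
- A proper irreducible variety of degree $\Delta$ lies in a hypersurface of degree at most $\Delta$.

The irreducible curve $\mathcal X_g$ parametrized by $(X,\operatorname{jet}_dg)$ lies in a component $\mathcal Z$ of the zero set of the recorded $A_j$. Record $\mathcal Z$. On $\mathcal Z$, each bound variable is algebraic over $X$ and the earlier variables, so $\dim\mathcal Z\le\rho+1$. Hence, for every $K\subseteq[d]$ of size $\rho+1$, some nonzero $F_K\in\overline{\mathbb F}[X,(Y_j)_{j\in K}]$ of degree at most $n^{2d}$ vanishes on $\mathcal Z$. We choose $F_K$ as a function of $\mathcal Z$ and $K$ only.

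An irreducible polynomial over $\overline{\mathbb F}$ is not a power of another polynomial, so it has a nonzero partial derivative. Fix one such derivative for each irreducible polynomial. Start from the irreducible factors of $F_K$, and repeatedly add the irreducible factors of the chosen derivatives. The sum of the degrees drops in each generation, so at most $n^{4d}$ polynomials arise.

Among them, take one of least degree that vanishes on $\mathcal X_g$. Its chosen derivative does not vanish on $\mathcal X_g$. By the chain rule, if all its $Y$-derivatives vanished on $\mathcal X_g$, then so would its $X$-derivative. So its $Y$-gradient at $\operatorname{jet}_dg$ is a nonzero vector in $\overline{\mathbb F}(X)^d$ supported on $K$.

The span of these gradients contains a nonzero vector supported on each set of $\rho+1$ coordinates. It therefore has dimension at least $d-\rho$. Record $d-\rho$ of the polynomials, say $F_1,\dots,F_{d-\rho}$, together with a maximal minor of their $Y$-Jacobian that is nonzero at $\operatorname{jet}_dg$.

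#### Passing to a small ball

Evaluated at $\operatorname{jet}_dg$, this minor is a nonzero rational function of degree $n^{O(d)}$. Since $q\le n^2$, a fixed extension of $\mathbb F$ of size $n^{O(d)}$ contains a point $x$ that is neither a zero of this function nor a pole of $g$.

Put $\sigma=\lceil n/(d\log^2n)\rceil$. Record $x$ and the first $\sigma+d$ Taylor coefficients of $g$ at $x$. The number of possible records is
$$n^{O(d_0^2)}\cdot2^{O(n/\log n)}=2^{O(n/\log n)}.$$

Fix a class and one function $g_0$ in it, and write $T=X-x$. The jets of all $g$ in the class are congruent modulo $T^\sigma$. They all solve $F_1=\dots=F_{d-\rho}=0$, and the recorded minor is a unit in $\overline{\mathbb F}[[T]]$ at each of them.

By the formal implicit function theorem, there is $\Phi\in\overline{\mathbb F}[[T,z_1,\dots,z_\rho]]^d$ such that $\operatorname{jet}_dg=\Phi(T,z(g))$ throughout the class. Here $z(g)$ consists of the $\rho$ coordinates of $\operatorname{jet}_dg-\operatorname{jet}_dg_0$ outside the minor, each of which is divisible by $T^\sigma$.

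Let $\deg A\le md$. The numerator of $A(\operatorname{jet}_dg)$ has degree at most $md^2h$. Put $\mu=\lfloor md^2h/\sigma\rfloor+1$, which is $O(d^4)$ because $d\ge\log^2n$.

Suppose that the coefficient of $T^az^e$ in $A(\Phi)$ vanishes whenever $a<\mu\sigma$ and $|e|<\mu$. Then $A(\operatorname{jet}_dg)$ is divisible by $T^{\mu\sigma}$ for every $g$ in the class. Since $\mu\sigma>md^2h$, it is zero. So the space of functions has dimension at most $\mu\sigma\cdot\mu^\rho$. By (10), the logarithm of this bound is
$$O(\log n+\rho\log d)=O(d/\log\log n).\qquad∎$$

## 8 The Field Size Is Optimal: Proof of Theorem 3.4

The constructions use multiplicative subgroups and subspace polynomials, which are standard sources of large lists [BKR10, AGG26].

**Items 1 and 2.** In item 2, put $M=L+1$. In both items $M\ge3$. Choose $\eta>0$ with $(1-\eta)M/2>\kappa$, and a large constant $s>2^M$. Let $q\equiv1\pmod s$ be prime, and let $\zeta\in\mathbb F$ have order $s$. Put
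$$e=(q-1)/s,\qquad a=\lfloor(1-\eta)n/s\rfloor,\qquad u=k-1-e.$$
For $s$ large enough, $u\ge0$ and $u+M^2a\le n$. Moreover, for some fixed $\varepsilon>0$,
$$u+Ma/2\ge(R+2\varepsilon)n.\tag{11}$$
With probability $1-o(1)$, every power of $\zeta$ equals $\alpha_i^e$ for at least $a$ indices $i$. Assume that this holds.

For item 1, consider the $M$ lines spanned by $(1,\zeta^j)$ with $j\in[M]$. Let $\mathcal F$ consist of all profiles with $a$ entries equal to each line, $u$ entries equal to $0$, and the remaining entries equal to $\mathbb F^2$. Then $c(\mathbb F^2)=2u+Ma$, and every line $U$ has $c(U)\ge u+(M-1)a$. Taking $U'=0$ in (1) and using (11) gives $R_{\mathcal P}\ge R+\varepsilon$.

For each $j\in[M]$, choose $a$ indices with $\alpha_i^e=\zeta^j$. Let $\Pi$ be the monic polynomial of degree $u$ that vanishes at $u$ other evaluation points. The pair $(\Pi,\Pi X^e)$ shows that $\mathcal C$ satisfies $\mathcal P$.

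For item 2, put $\zeta_j=\zeta^{2^j}$ for $0\le j\le L$. The products $\zeta_j\zeta_{j'}$ with $j<j'$ are distinct. For each such pair, choose $a$ indices with $\alpha_i^e=\zeta_j\zeta_{j'}$, and let $\Pi$ vanish at $u$ other points as before.

The polynomials $f_j=\Pi\cdot(X^e/\zeta_j+\zeta_j)$ are distinct and have degree $k-1$. All of them agree at the roots of $\Pi$, and $f_j,f_{j'}$ agree at the indices chosen for that pair. Let the received word take these common values, and share the remaining coordinates evenly among the $f_j$. Each $f_j$ then has at least
$$u+La+\frac{n-u-\binom M2a}M-1=\frac{n+L(u+Ma/2)}{L+1}-1$$
agreements. By (11), all $L+1$ codewords lie within distance $\frac L{L+1}(1-R-\varepsilon)n$.

**Item 3.** Let $q$ be a power of $2$, and choose an integer $a$ with $\frac{1-R}{4\kappa}<2^{-a}\le\frac{1-R}{2\kappa}$. The field has at least $q^a2^{-a^2}$ $\mathbb F_2$-subspaces $A$ of codimension $a$. Their root polynomials contain only monomials of the form $X^{2^j}$. Fixing $a-1$ coefficients, we find $\Omega(q)$ of them of the form $G-f_A$, with a common $G$ and $\deg f_A\le q/4^a$ [BKR10].

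Put $u=k-1-q/4^a$, which is nonnegative because $\kappa\ge1/R$. Let $\Pi=\prod_{i\le u}(X-\alpha_i)$. With probability $1-o(1)$, every codeword $\Pi f_A$ agrees with $\Pi G$ in at least
$$u+\big(2^{-a}(1-R)-o(1)\big)n\ \ge\ k+\Big(\frac{(1-R)^2}{8\kappa}-o(1)\Big)n$$
coordinates. ∎

## References

- [AGG26] O. Alrabiah, R. Goyal, V. Guruswami. Combinatorial limitations of list-decoding Reed–Solomon codes. arXiv:2611.07607.
- [AGGLZ25] O. Alrabiah, Z. Guo, V. Guruswami, R. Li, Z. Zhang. Random Reed–Solomon codes achieve list-decoding capacity with linear-sized alphabets. arXiv:2304.09445.
- [BCPZZ26] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
- [BGM23] J. Brakensiek, S. Gopi, V. Makam. Generic Reed–Solomon codes achieve list-decoding capacity. STOC 2023.
- [BKR10] E. Ben-Sasson, S. Kopparty, J. Radhakrishnan. Subspace polynomials and limits to list decoding of Reed–Solomon codes. IEEE Trans. Inf. Theory 56, 2010.
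- [BP89] E. Bombieri, J. Pila. The number of integral points on arcs and ovals. Duke Math. J. 59, 1989.
- [GGSW26] R. Goyal, V. Guruswami, Y. Sun, M. Wootters. Improved LCL equivalences and curve decoding alphabet sizes. arXiv:2610.38862.
- [GZ23] Z. Guo, Z. Zhang. Randomly punctured Reed–Solomon codes achieve the list decoding capacity over polynomial-size alphabets. FOCS 2023.
- [Hei83] J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. Theoret. Comput. Sci. 24, 1983.
- [Jer26] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes. arXiv:2609.05870.
- [Kai80] T. Kailath. *Linear Systems*, Chapter 6. Prentice-Hall, 1980.
- [LMS25] M. Levi, J. Mosheiff, N. Shagrithaya. Random Reed–Solomon codes and random linear codes are locally equivalent. FOCS 2025.
- [RBG01] L. Rónyai, L. Babai, M. K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. J. Amer. Math. Soc. 14, 2001.
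- [Sch80] W. M. Schmidt. *Diophantine Approximation*. Lecture Notes in Mathematics 785, Springer, 1980.
- [ST20] C. Shangguan, I. Tamo. Combinatorial list-decoding of Reed–Solomon codes beyond the Johnson radius. STOC 2020.
- [VC71] V. N. Vapnik, A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. Theory Probab. Appl. 16, 1971.
- [YZ26] C. Yuan, R. Zhu. Thresholds for local coordinate-wise linear properties of random one-point AG codes. arXiv:2610.12019.

## Appendix A: Independent Evaluation Points

We prove the last sentence of Theorem 3.1, which concerns the model used in [LMS25].

Let $\alpha_1,\dots,\alpha_n$ be independent and uniform. Set $\beta_i=\alpha_i$ unless $\alpha_i\in\{\beta_1,\dots,\beta_{i-1}\}$, in which case choose $\beta_i$ uniformly from the unused points. Then $\beta$ is a uniform tuple of distinct points.

Each index falls in $I=\{i:\alpha_i\ne\beta_i\}$ with conditional probability at most $n/q\le\varepsilon/10$. So $|I|\le t:=\lfloor\varepsilon n/5\rfloor$ with probability $1-e^{-\Omega(n)}$. We apply the theorem to $\beta$ with $\varepsilon/2$.

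Below the threshold, suppose that $P$ has distinct entries and degree below $k$, and satisfies a profile of $\mathcal F$ at $\alpha$. Then $P\prod_{i\in I}(X-\beta_i)$ has distinct entries and degree below $k+t$, and satisfies the same profile at $\beta$. This happens with probability $e^{-\Omega(n)}$.

Above the threshold, with probability $1-e^{-\Omega(n)}$ some $P$ with distinct entries and degree below $k-2t$ satisfies a profile of $\mathcal F$ at $\beta$. Then $P\prod_{i\in I}(X-\alpha_i)$ satisfies it at $\alpha$ and has degree below $k-t\le n-|I|$. Since $\alpha$ contains at least $n-|I|$ distinct points, the resulting codewords are distinct. ∎
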